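\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\rB}{\mathrm{B}}
\newcommand{\rI}{\mathrm{I}}
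\newcommand{\rM}{\mathrm{M}}
\newcommand{\rs}{\mathrm{s}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Out}{\operatorname{Out}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\cMt}{\widetilde{\mathcal{M}}}

\begin{document}

\title[Classification of mixing free Bogoljubov automorphisms]{Classification of mixing free Bogoljubov automorphisms up to outer conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify, up to outer conjugacy, the free Bogoljubov automorphisms of $\rL(\F_\infty)$ associated with all mixing orthogonal transformations $U$. A complete invariant consists of the singular part of $U$, multiplicity included, and of whether the absolutely continuous part is zero. If the singular part is nonzero, every outer conjugacy is an inner perturbation of a conjugacy. The same rigidity holds for flows, and it classifies families of factors of type ${\rm III}_\lambda$, $0<\lambda\leq 1$. The main tool is an inequality for circular processes with singular spectrum. We prove it with random matrices and information theory, and use it in place of spectral gap in a deformation/rigidity argument.
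\end{abstract}

\subjclass[2020]{46L10, 46L36, 46L40, 46L54}
\keywords{Free Bogoljubov automorphisms; Outer conjugacy; Deformation/rigidity theory; Random matrices; Type ${\rm III}$ factors}

\maketitle

\section{Introduction}

Voiculescu's free Gaussian functor \cite{Vo85} turns an orthogonal transformation $U$ of a real Hilbert space $H$ into a trace preserving automorphism $\sigma^U$ of $\Gamma(H)\cong\rL(\F_{\dim H})$, called a \emph{free Bogoljubov automorphism}. Shlyakhtenko's free Araki--Woods factors \cite{Sh96} come from a nontracial version of the functor, in which the free Bogoljubov flow of a representation of $\R$ is the modular flow. The modular flow is intrinsic only up to inner automorphisms. So the isomorphism problem for these factors is an instance of a general question: how much of $U$ does $\sigma^U$ remember modulo inner automorphisms? On the hyperfinite ${\rm II_1}$ factor no spectral information survives, because all aperiodic automorphisms are outer conjugate \cite{Co75}.

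Houdayer, Shlyakhtenko and Vaes \cite{HSV16} answered the question for a large family of free Araki--Woods factors, and Isono \cite{Is26} carried their invariant over to the $q$-deformed factors. The method needs eigenvectors. These produce a nonamenable centralizer, and spectral gap then removes the inner perturbation. Other rigidity results for such actions rest on a rigidity property of the acting group \cite{Po01}, or again on eigenvectors \cite{Ra12}. Neither is available for a mixing representation of $\Z$ or $\R$. In that case free entropy separates singular spectrum from Lebesgue spectrum \cite{Sh02,HS09,Ha15}. We know of no published result that distinguishes two mixing singular representations modulo inner automorphisms.

In this paper we answer the question for all mixing transformations in the tracial setting. All real Hilbert spaces are separable. We call $U\in\cO(H)$ \emph{mixing} if $U^t\to0$ weakly as $t\to\infty$. We write $H=H_\rs\oplus H_\ac$ and $U=U_\rs\oplus U_\ac$ for the decomposition into the parts with singular and with absolutely continuous spectrum. A \emph{stable outer conjugacy} from $\sigma^V$ to $\sigma^U$, where $V\in\cO(K)$, is an isomorphism
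$$\pi:\Gamma(K)\ovt\rB(\ell^2)\to\Gamma(H)\ovt\rB(\ell^2)$$
such that $\pi\circ(\sigma^V\ot\id)\circ\pi^{-1}=\Ad w\circ(\sigma^U\ot\id)$ for some unitary $w$. It need not preserve the trace.

\begin{letterthm}\label{thmA}
Let $U$ and $V$ be mixing orthogonal transformations of nonzero real Hilbert spaces. The following statements are equivalent.
\begin{itemize}
\item[(i)] $\sigma^U$ and $\sigma^V$ are stably outer conjugate.
\item[(ii)] $\sigma^U$ and $\sigma^V$ are conjugate.
\item[(iii)] $U_\rs\cong V_\rs$, and $U_\ac$, $V_\ac$ are both zero or both nonzero.
\end{itemize}
\end{letterthm}

No quantitative form of singularity is assumed. For instance, let $a=(a_k)$ be a sequence in $[-1/2,1/2]$ that tends to $0$ and is not in $\ell^2$, however slowly $\sum a_k^2$ diverges. Let $U_a$ have simple spectrum, with spectral measure the Riesz product $\prod_k(1+a_k\cos 4^k\theta)$. By Theorem \ref{thmA} and \cite{Pe75}, $\sigma^{U_a}$ and $\sigma^{U_b}$ are outer conjugate if and only if $a-b\in\ell^2$.

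The implication (iii) $\Rightarrow$ (ii) is deduced from the recent isomorphism of the free group factors \cite{OA26,Sh26}. The main implication is (i) $\Rightarrow$ (ii). It follows from a description of all outer conjugacies, in which nothing is assumed about $U$.

\begin{letterthm}\label{thmB}
Let $V\in\cO(K)$ be mixing with $K_\rs\neq0$, and let $U\in\cO(H)$ be arbitrary. Every stable outer conjugacy from $\sigma^V$ to $\sigma^U$ is an inner perturbation of $\pi_0\ot\id$, where $\pi_0:\Gamma(K)\to\Gamma(H)$ is a conjugacy. The restriction of $\pi_0$ to $\Gamma(K_\rs)$ is induced by an orthogonal intertwiner of $K_\rs$ onto $H_\rs$.
\end{letterthm}

In particular, when $V$ is mixing and singular, the centralizer of $\sigma^V$ in $\Out(\Gamma(K))$ is the centralizer of $V$ in $\cO(K)$. Theorem \ref{thmB} fails without the assumption $K_\rs\neq0$, see Remark \ref{rem.sharp}. For flows, we get the following.

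\begin{lettercor}\label{corC}
Let $U$ and $V$ be orthogonal representations of $\R$, with $V$ mixing and $V_\rs\neq0$. If the free Bogoljubov flows $\sigma^U$ and $\sigma^V$ are cocycle conjugate, then they are conjugate and $U_\rs\cong V_\rs$. If moreover $V$ is singular, then $U\cong V$.
\end{lettercor}

These results classify type ${\rm III}$ factors. Fix a flow $\theta$ on the hyperfinite ${\rm II}_\infty$ factor $R_{0,1}$ with $\Tr\circ\theta_t=e^{-t}\Tr$. For $U\in\cO(H)$ and $0<\lambda<1$, resp.\ for an orthogonal representation $U$ of $\R$ on $H$, put
$$M_\lambda(U)=(\Gamma(H)\ovt R_{0,1})\rtimes_{\sigma^U\ot\theta_{-\log\lambda}}\Z,\qquad
M_1(U)=(\Gamma(H)\ovt R_{0,1})\rtimes_{\sigma^U\ot\theta}\R .$$
If $\dim H\geq2$, these are factors of type ${\rm III}_\lambda$ and ${\rm III}_1$.

\begin{lettercor}\label{corD}
\begin{itemize}
\item[(i)] Let $0<\lambda<1$ and let $U,V$ be as in Theorem \ref{thmA}. Then $M_\lambda(U)\cong M_\lambda(V)$ if and only if condition {\rm(iii)} of Theorem \ref{thmA} holds.
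\item[(ii)] Let $U,V$ be orthogonal representations of $\R$, with $V$ nonzero, mixing and singular. Then $M_1(U)\cong M_1(V)$ if and only if $U\cong V$.
\end{itemize}
\end{lettercor}

For other nonconjugate trace scaling flows on a single factor, see \cite{CN26}. We stress that we do \emph{not} classify the mixing free Araki--Woods factors themselves. Our proof uses the trace in an essential way, as explained in Remark \ref{rem.typeIII}.

We outline the proof of Theorem \ref{thmB}. Suppose that an outer conjugacy is not an inner perturbation of a conjugacy. Popa's malleable deformation of $\sigma^U$ then produces two copies of a circular process $t\mapsto s(V^t\xi)$ that are almost conjugate at each time $t$, by unitaries $v_t$ that are almost orthogonal at distant times. Theorem \ref{thm.key} shows that this is impossible for many orthogonal vectors $\xi$ with singular spectrum. The reason is a count in a Gaussian matrix model. On a long interval, the process has few degrees of freedom, and a sample of times of comparable size detects this. The unitaries attached to the sample carry too little information to turn one copy into the other.

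Gaussian concentration was used for rigidity by Hayes \cite{Ha20}, and entropy along sparse sets of times goes back to Kushnirenko \cite{Ku67}. A general singular measure spreads its mass over unboundedly many scales, each requiring its own sample size. We control all scales at once with an entropy inequality from coding theory \cite{ABELS96}.

\tableofcontents

\section{Preliminaries}\label{sec.prelim}

In a tracial von Neumann algebra we put $\langle x,y\rangle=\tau(y^*x)$. The normalized trace on $\rM_N(\C)$ is $\tr$. A trace preserving automorphism $\beta$ is \emph{mixing} if $\tau(x\beta^t(y))\to\tau(x)\tau(y)$ for all $x,y$.

\subsection*{Free Bogoljubov automorphisms}

The algebra $\Gamma(H)$ acts in standard form on the full Fock space of the complexification $H_\C$. It is generated by the operators $s(\xi)=\ell(\xi)+\ell(\bar\xi)^*$, $\xi\in H_\C$, and $\|s(\xi)\|_2=\|\xi\|$. Right multiplication by $s(\xi)$ is $r(\xi)+r(\bar\xi)^*$, where $r$ denotes right creation. We have $\sigma^U(s(\xi))=s(U\xi)$, and direct sums become free products. If $U$ is mixing, so is $\sigma^U$. If $U$ has no eigenvector in $H_\C$, then $\sigma^U$ is ergodic.

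Let $H_+\subset H_\C$ be the spectral subspace of $U$ for the open upper half circle. It is orthogonal to $\overline{H_+}$, so $s$ maps orthonormal families in $H_+$ to $*$-free families of standard circular elements. If $U$ is mixing, then $H_\C=H_+\oplus\overline{H_+}$.

\subsection*{Operator valued circular systems}

Let $A$ be a ${\rm II_1}$ factor and $\cH$ a Hilbert $A$-bimodule. We denote by $\Phi(A,\cH)\supset A$ the tracial von Neumann algebra of the $A$-valued semicircular system associated with the symmetric bimodule $\cH\oplus\overline{\cH}$. We use three properties of this construction, see \cite{Sh97b,KV16}.
\begin{itemize}
\item[($\Phi$1)] It is functorial. A unitary $W:\cH\to\cH'$ with $W(a\zeta b)=\gamma(a)W(\zeta)\gamma(b)$, for an automorphism $\gamma$ of $A$, induces an isomorphism extending $\gamma$.
\item[($\Phi$2)] Direct sums of bimodules become free products with amalgamation over $A$.
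\item[($\Phi$3)] If $p\in A$ is a projection and $\cH=\rL^2(A)p\ot E\ot p\rL^2(A)$, then $\Phi(A,\cH)$ is generated by $A$ and the elements $pc(\xi)p$, where $(c(\xi))_{\xi\in E}$ is a circular system that is free from $A$. Hence $p\Phi(A,\cH)p=pAp*\rL(\F_{2\dim E})$.
\end{itemize}

\subsection*{Matrix ultraproducts}

A \emph{matrix ultraproduct} is a tracial ultraproduct $\prod_\omega\rM_{N_k}(\C)$ with $N_k\to\infty$. We say that a tracial inclusion $M\subset\Mt$ has the \emph{extension property} if every trace preserving embedding of $M$ into a matrix ultraproduct extends to a trace preserving embedding of $\Mt$ into the same ultraproduct.

\begin{lem}\label{lem.ext}
Let $P$ be a separable ${\rm II_1}$ factor. Put $\cM=P\ovt\rB(\ell^2)$ and $\cMt=(P*\Gamma(H))\ovt\rB(\ell^2)$. For every nonzero finite projection $p\in\cM$, the inclusion $p\cM p\subset p\cMt p$ has the extension property.
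\end{lem}

\begin{proof}
By asymptotic freeness \cite{Vo91,Vo98}, a matrix ultraproduct contains an infinite semicircular system that is free from any given separable subalgebra. So $P\subset P*\Gamma(H)$ has the extension property.

An embedding of $p\cM p$ into a matrix ultraproduct $\cU$ amplifies to a unital embedding $\iota:\cM\to\cU\ovt\rB(\ell^2)$. The matrix units $\iota(1\ot e_{ij})$ identify the target with $\cU_1\ovt\rB(\ell^2)$, and $\iota$ with $\iota_1\ot\id$ for an embedding $\iota_1:P\to\cU_1$. As a finite amplification of $\cU$, the algebra $\cU_1$ is again a matrix ultraproduct. Extend $\iota_1$ to $P*\Gamma(H)$, tensor with $\id$ and cut by $p$.
\end{proof}

\subsection*{Entropy and sampling}

We write $\Ent$ for Shannon entropy and $\rI$ for mutual information. The first lemma is a version of the bias bound of Russo and Zou \cite{RZ16}.

\begin{lem}\label{lem.bias}
Let $Y$ be a standard Gaussian vector in a Euclidean space, $D$ a random variable taking finitely many values, and $Y'$ a copy of $Y$ independent of $D$. If $F(\,\cdot\,,\delta)$ is $L(\delta)$-Lipschitz for each value $\delta$ of $D$, then
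$$\E F(Y,D)\leq\E F(Y',D)+\bigl(2\,\E L(D)^2\;\rI(Y;D)\bigr)^{1/2}.$$
\end{lem}

\begin{proof}
Let $\gamma$ be the law of $Y$. Let $\gamma_\delta$ be its law given $D=\delta$, and $k(\delta)$ the relative entropy of $\gamma_\delta$ with respect to $\gamma$. An $L$-Lipschitz function $f$ with $\gamma(f)=0$ satisfies $\log\gamma(e^{\lambda f})\leq\lambda^2L^2/2$. The variational formula for relative entropy gives $\lambda\gamma_\delta(f)\leq k(\delta)+\lambda^2L^2/2$ for all $\lambda>0$. So $\gamma_\delta(f)\leq L\sqrt{2k(\delta)}$. Now average over $\delta$, using $\E k(D)=\rI(Y;D)$ and the Cauchy--Schwarz inequality.
\end{proof}

The second lemma is a form of the converse bound for priority encoding \cite{ABELS96}.

\begin{lem}\label{lem.priority}
Let $X=(X^0,\ldots,X^\Lambda)$ have independent components. Let $W_1,W_2,\ldots$ take finitely many values and be i.i.d.\ conditionally on $X$. For all integers $1\leq m_0\leq m_1\leq\cdots$,
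$$\sum_{l=0}^\Lambda\frac1{m_l}\,\rI(X^l;W_1,\ldots,W_{m_l})\leq\rI(X;W_1).$$
\end{lem}

\begin{proof}
Put $h_l(m)=m^{-1}\Ent(W_1,\ldots,W_m\mid X^0,\ldots,X^{l-1})$. Given $X^0,\ldots,X^{l-1}$, the sequence $(W_i)$ is stationary, so $h_l(m)$ is nonincreasing in $m$. Since $X^l$ is independent of the earlier components,
\begin{align*}
\rI(X^l;W_1,\ldots,W_{m_l})&\leq\rI(X^l;W_1,\ldots,W_{m_l}\mid X^0,\ldots,X^{l-1})\\
&=m_l\bigl(h_l(m_l)-h_{l+1}(m_l)\bigr)\leq m_l\bigl(h_l(m_l)-h_{l+1}(m_{l+1})\bigr).
\end{align*}
The sum telescopes, and $\Ent(W_1\mid X)\leq h_l(m)\leq\Ent(W_1)$ for all $l,m$.
\end{proof}

Let $Q,T\geq1$ be integers. The uniform measure on $\{0,\ldots,T-1\}$ is at most $Q$ times the Haar measure of $\Z/QT\Z$. Let $t$ have this uniform law, or be the difference of two independent variables with this law. Then, for distinct $QT$-th roots of unity $\omega_j$,
\begin{equation}\label{eq.parseval}
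\E\Bigl|\sum_ja_j\omega_j^t\Bigr|^2\leq Q\sum_j|a_j|^2 .
\end{equation}

\begin{lem}\label{lem.sampling}
Let $(\omega_j)_{j\in J}$ be distinct $QT$-th roots of unity. Let $t_1,\ldots,t_m$ be independent and uniform in $\{0,\ldots,T-1\}$, with $m\geq|J|$. There is a function $S$ of $(t_1,\ldots,t_m)$ with $\E S^2\leq100\,Q$ such that
$$\frac1m\sum_{i=1}^m\Bigl\|\sum_j\omega_j^{t_i}x_j\Bigr\|\leq S\Bigl(\sum_j\|x_j\|^2\Bigr)^{1/2}$$
for all vectors $x_j$ in a finite dimensional Hilbert space.
\end{lem}

\begin{proof}
For $a$ in the unit ball of $\ell^2(J)$, put $f_a(t)=\Re\sum_ja_j\omega_j^t$. Let $S_0=\sup_a\frac1m\sum_i|f_a(t_i)|$. By \eqref{eq.parseval}, $\E|f_a(t_1)|\leq\sqrt Q$. Let $\varepsilon_i$ be independent random signs. Symmetrization and the contraction principle \cite[Lemma 6.3, Theorem 4.12]{LT91} give
$$(\E S_0^2)^{1/2}\leq\sqrt Q+4\Bigl(\E\sup_a\Bigl|\frac1m\sum_i\varepsilon_if_a(t_i)\Bigr|^2\Bigr)^{1/2}=\sqrt Q+4\sqrt{|J|/m}\leq5\sqrt Q .$$
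If $g$ is a standard Gaussian vector in the underlying real Hilbert space, then $\|x\|=\sqrt{\pi/2}\;\E|\Re\langle x,g\rangle|$ and $\E|\langle x,g\rangle|^2=2\|x\|^2$. Apply the definition of $S_0$ to the coefficients $\langle x_j,g\rangle$ and average over $g$. This shows that we can take $S=2S_0$.
\end{proof}

\section{An inequality for circular processes with singular spectrum}\label{sec.key}

\begin{thm}\label{thm.key}
There is a universal constant $C$ with the following property. Let $V\in\cO(K)$. Let $\xi_1,\ldots,\xi_n\in K_+$ be unit vectors that have singular spectral measures and generate pairwise orthogonal invariant subspaces. Let $\Gamma(K)\subset\Mt$ have the extension property and let $\rho$ be a trace preserving automorphism of $\Mt$. Let $(v_t)_{t\geq0}$ be unitaries in $\Mt$ such that
$$\lim_{r\to\infty}\ \sup_{|t-t'|\geq r}|\tau(v_{t'}^*v_t)|=0 .$$
Then
$$\limsup_{T\to\infty}\ \frac1{nT}\sum_{b=1}^n\sum_{t=0}^{T-1}\Re\bigl\langle v_t\,s(V^t\xi_b)\,v_t^*,\ \rho(s(V^t\xi_b))\bigr\rangle\leq Cn^{-1/5}.$$
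\end{thm}

We will discretize the spectral measures and sort the frequencies by decreasing weight. A random matrix estimate bounds one triangular half of the resulting double sum. The other half is the same expression for $\rho^{-1}$.

Fix integers $n,Q,T,d\geq1$. For each $b\leq n$, fix $d_b\leq d$, distinct $QT$-th roots of unity $\omega_{b,1},\ldots,\omega_{b,d_b}$ and weights $c_{b,1}\geq\cdots\geq c_{b,d_b}>0$ with $\sum_jc_{b,j}^2\leq1$. Put $c_{b,j}=0$ for $j>d_b$. For $l\geq0$, define
$$J_{b,l}=\{j\leq d_b:2^l\leq j<2^{l+1}\},\qquad a_{b,l}=2^{l/2}c_{b,2^l}.$$
Since the weights decrease,
\begin{equation}\label{eq.condense}
\sum_{j\in J_{b,l}}c_{b,j}^2\leq a_{b,l}^2,\qquad\sum_{j\in J_{b,l}}c_{b,j}^4\leq2^{-l}a_{b,l}^4,\qquad\sum_la_{b,l}^2\leq2 .
\end{equation}
For families $x=(x_{b,j})$, $z=(z_{b,j})$ and $u=(u_t)_{0\leq t<T}$ in a tracial von Neumann algebra, put
$$x_b^l(t)=\sum_{j\in J_{b,l}}c_{b,j}\,\omega_{b,j}^t\,x_{b,j},\qquad\hat z_b^{\,l}(t)=\tfrac12z_b^l(t)+\sum_{k<l}z_b^k(t),$$
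$$\cA(x,u,z)=\frac1{nT}\sum_{t=0}^{T-1}\sum_{b,l}\Re\bigl\langle u_t\,x_b^l(t)\,u_t^*,\ \hat z_b^{\,l}(t)\bigr\rangle .$$
Given $\kappa>0$ and an integer $r\geq1$, we call $(u,z)$ \emph{admissible} if
\begin{itemize}
\item[(a)] $\|u_t\|\leq1$ for all $t$, and $|\tau(u_{t'}^*u_t)|\leq\kappa$ whenever $|t-t'|\geq r$;
\item[(b)] $\|\sum_j\lambda_jz_{b,j}\|_2\leq2(\sum_j|\lambda_j|^2)^{1/2}$ for all $b$ and all scalars $\lambda_j$.
\end{itemize}

\begin{prop}\label{prop.matrix}
Let $X=(X_{b,j})$ be independent $N\times N$ matrices whose entries are independent centered complex Gaussians of variance $1/N$. Let $\Sigma_N(X)$ be the supremum of $\cA(X,u,z)$ over all admissible $(u,z)$ in $\rM_N(\C)$. For every integer $R\geq1$,
$$\E\,\Sigma_N(X)\leq300\Bigl(\eta+\sqrt{QR/n}\Bigr),\qquad\text{where}\quad\eta^2=\kappa^2Q+\frac1R+\frac{rd}T .$$
\end{prop}

\begin{proof}
By separability and monotone convergence, it suffices to bound $\E\cA(X,u,z)$ when $(u,z)$ is a Borel function of $X$ taking finitely many admissible values.

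\emph{Step 1: sampling and rounding.} A maximal $1/2$-separated subset $\mathcal N$ of the operator norm unit ball $\mathcal B$ of $\rM_N(\C)$ has at most $5^{2N^2}$ elements. Every real linear functional $f$ satisfies $\max_{\mathcal B}f\leq\max_{\mathcal N}f+\frac12\max_{\mathcal B}f$. So $\mathcal B$ lies in the convex hull of $\cV=2\mathcal N$.

Conditionally on $X$, choose i.i.d.\ triples $W_i=(t_i,g_i,h_i)$ as follows. The time $t_i$ is uniform in $\{0,\ldots,T-1\}$. Given $X$ and $t_i$, the matrices $g_i,h_i\in\cV$ are independent and both have mean $u_{t_i}$. The times are independent of $X$, so that
\begin{equation}\label{eq.budget}
\rI(X;W_1)\leq2\log|\cV|\leq7N^2 .
\end{equation}
Put $m_l=R2^l$, $D_l=(W_1,\ldots,W_{m_l})$ and $X^l=(X_{b,j})_{b\leq n,\,j\in J_{b,l}}$. For a family $Y$ of matrices indexed like $X^l$, define
$$F_l(Y,D_l)=\sup_{z}\ \sum_b\frac1{m_l}\sum_{i\leq m_l}\Re\bigl\langle g_i\,Y_b^l(t_i)\,h_i^*,\ \hat z_b^{\,l}(t_i)\bigr\rangle,$$
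where the supremum is over all families $z$ satisfying (b). Since the sampling and the rounding are unbiased,
\begin{equation}\label{eq.unbiased}
n\,\E\cA(X,u,z)\leq\sum_l\E F_l(X^l,D_l).
\end{equation}

\emph{Step 2: decoupling.} Let $Y$ be a copy of $X$ that is independent of $X$ and of all $W_i$. We have $\|\hat z_b^{\,l}(t)\|_2\leq2$ and $\|g_i\|,\|h_i\|\leq2$. Let $S_{b,l}$ be given by Lemma \ref{lem.sampling} for $J_{b,l}$ and $t_1,\ldots,t_{m_l}$. For the norm $(\sum_{b,j}\|\cdot\|_2^2)^{1/2}$, the function $F_l(\,\cdot\,,D_l)$ is then $L_l$-Lipschitz, where
$$L_l^2=64\sum_bc_{b,2^l}^2\,S_{b,l}^2 .$$
By \eqref{eq.condense}, $\sum_lm_l\,\E L_l^2\leq6400\,QR\sum_{b,l}a_{b,l}^2\leq12800\,QRn$. For the same norm, $\sqrt2\,N X^l$ is a standard Gaussian vector. Lemma \ref{lem.bias}, the Cauchy--Schwarz inequality, Lemma \ref{lem.priority} and \eqref{eq.budget} give
\begin{equation}\label{eq.decouple}
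\begin{split}
\sum_l\bigl(\E F_l(X^l,D_l)-\E F_l(Y^l,D_l)\bigr)
&\leq\frac1N\sum_l\bigl(\E L_l^2\;\rI(X^l;D_l)\bigr)^{1/2}\\
&\leq\frac1N\Bigl(\sum_lm_l\,\E L_l^2\Bigr)^{1/2}\Bigl(\sum_l\frac{\rI(X^l;D_l)}{m_l}\Bigr)^{1/2}\\
&\leq300\sqrt{QRn}.
\end{split}
\end{equation}

\emph{Step 3: the decoupled term.} Put
$$G_{b,j}^l=\frac1{m_l}\sum_{i\leq m_l}\omega_{b,j}^{-t_i}\,g_i\,Y_b^l(t_i)\,h_i^* .$$
Since (b) implies $\|z_{b,j}\|_2\leq2$, we get from \eqref{eq.condense} that
\begin{equation}\label{eq.FG}
F_l(Y^l,D_l)\leq2\sum_b\sum_{k\leq l}a_{b,k}\Bigl(\sum_{j\in J_{b,k}}\|G_{b,j}^l\|_2^2\Bigr)^{1/2}.
\end{equation}
Fix $b$ and $k\leq l$ with $J_{b,l}\neq\emptyset$, so that $2^l\leq d$. Define
$$A(t)=\sum_{j\in J_{b,k}}\omega_{b,j}^{-t},\qquad B(t)=\sum_{j\in J_{b,l}}c_{b,j}^2\,\omega_{b,j}^t .$$
For every matrix $y$ we have $\E(Y_{b,j'}^*\,y\,Y_{b,j})=\delta_{jj'}\tr(y)1$. Integrating first over $Y$, we find
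$$\E\sum_{j\in J_{b,k}}\|G_{b,j}^l\|_2^2=\frac1{m_l^2}\sum_{i,i'\leq m_l}\E\Bigl(\tr(g_{i'}^*g_i)\,\tr(h_i^*h_{i'})\,(AB)(t_i-t_{i'})\Bigr).$$
By \eqref{eq.condense}, $|AB|\leq2^ka_{b,l}^2$ everywhere. By \eqref{eq.parseval} and \eqref{eq.condense},
$$\E|(AB)(t_i-t_{i'})|\leq Q\,2^{(k-l)/2}a_{b,l}^2\qquad\text{for } i\neq i'.$$
For $i=i'$, the product of the two traces is at most $16$. For $i\neq i'$, its conditional expectation given $X,t_i,t_{i'}$ equals $|\tr(u_{t_{i'}}^*u_{t_i})|^2$. This is at most $1$, and it is at most $\kappa^2$ outside the event $|t_i-t_{i'}|<r$, whose probability is at most $2r/T$. Therefore
\begin{align*}
\E\sum_{j\in J_{b,k}}\|G_{b,j}^l\|_2^2&\leq\Bigl(\frac{16\cdot2^k}{R\,2^l}+\frac{2r\,2^k}T+\kappa^2Q\,2^{(k-l)/2}\Bigr)a_{b,l}^2\leq16\,\eta^2\,2^{(k-l)/2}a_{b,l}^2 .
\end{align*}
Insert this in \eqref{eq.FG}. Since $\sum_{i\geq0}2^{-i/4}<7$, Young's inequality and \eqref{eq.condense} give
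$$\sum_l\E F_l(Y^l,D_l)\leq8\eta\sum_b\sum_{k\leq l}2^{(k-l)/4}a_{b,k}\,a_{b,l}\leq112\,\eta\,n .$$
With \eqref{eq.unbiased} and \eqref{eq.decouple}, this proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.key}]
Put $Q=\lceil n^{1/5}\rceil$ and $R=Q^2$. Fix $\kappa>0$, and choose $r$ such that $|\tau(v_{t'}^*v_t)|<\kappa$ whenever $|t-t'|\geq r$. Choose a compact Lebesgue null set $E\subset\T$ that has mass at least $1-Q^{-2}$ for the spectral measure of each $\xi_b$.

Given $T$, partition $\T$ into $QT$ equal arcs centered at the $QT$-th roots of unity. Let $d=d(T)$ be the number of arcs that meet $E$. Since $E$ is compact and null, $d(T)/T\to0$. Write the nonzero spectral components of $\xi_b$ in these $d$ arcs as $c_{b,j}\xi_{b,j}$, with $\|\xi_{b,j}\|=1$ and $c_{b,1}\geq c_{b,2}\geq\cdots>0$. Let $\omega_{b,j}$ be the centers of the corresponding arcs. The vectors $\xi_{b,j}$ are orthonormal in $K_+$, and
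$$\Bigl\|V^t\xi_b-\sum_jc_{b,j}\,\omega_{b,j}^t\,\xi_{b,j}\Bigr\|\leq\frac{\pi+1}Q\leq\frac5Q\qquad\text{for }0\leq t<T .$$
Put $x_{b,j}=s(\xi_{b,j})$ and $v_t'=\rho^{-1}(v_t^*)$. Note that
$$\Re\langle v_t\,x_b^l(t)\,v_t^*,\rho(x_b^k(t))\rangle=\Re\langle v_t'\,x_b^k(t)\,v_t'^{*},\rho^{-1}(x_b^l(t))\rangle .$$
Split the sum over $(k,l)$ into two triangles that share the diagonal equally. The $T$-th average in the theorem is then at most
\begin{equation}\label{eq.triangles}
\frac{10}Q+\cA(x,v,\rho(x))+\cA(x,v',\rho^{-1}(x)).
\end{equation}
Both $(v,\rho(x))$ and $(v',\rho^{-1}(x))$ satisfy (a) with strict inequalities for the traces, and (b) with the constant $1$ in place of $2$.

Let $(u,z)$ be either of these pairs and let $B_T$ be the bound in Proposition \ref{prop.matrix}. We claim that $\cA(x,u,z)\leq2B_T$. Complete the normalized real and imaginary parts of the $\xi_{b,j}$ to an orthonormal basis of $K$. Model the corresponding semicircular system by independent GUE matrices, so that $x$ is modeled by $X$. As $N\to\infty$, the joint moments converge in probability \cite{Vo91}, and each matrix has norm at most $3$ with probability tending to $1$. Since $\Sigma_N\geq0$, the event $\Sigma_N(X)\leq2B_T$ has probability at least $1/2$ for every $N$.

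By a diagonal argument, we can therefore choose realizations in these events that define a trace preserving embedding of $\Gamma(K)$ into a matrix ultraproduct. Extend the embedding to $\Mt$. Lift each $u_t$, $0\leq t<T$, to a sequence of contractions, and each $z_{b,j}$ to a bounded sequence. Along the ultrafilter, the lifts are eventually admissible and the values of $\cA$ converge to $\cA(x,u,z)$. This proves the claim.

So \eqref{eq.triangles} is at most $10/Q+4B_T$. Let $T\to\infty$ and then $\kappa\to0$. The limit superior in the theorem is at most $10/Q+1200\,(1/Q+\sqrt{Q^3/n})$, which is at most $5000\,n^{-1/5}$.
\end{proof}

\section{Conjugacies of free Bogoljubov automorphisms}\label{sec.conj}

The existence of conjugacies in Theorem \ref{thmA} comes from the next result. Its proof combines the isomorphisms $\rL(\F_n)\cong\rL(\F_\infty)$, $n\geq2$, of \cite{OA26} (see also \cite{Sh26}) with a change of bimodule in the style of \cite{Sh97a} and \cite[Section 7]{HSV16}.

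\begin{thm}\label{thm.isom}
Let $U\in\cO(H)$ have absolutely continuous spectrum, with $H\neq0$. Then $\sigma^U$ is conjugate to $\sigma^S$, where $S$ is the real bilateral shift of infinite multiplicity.
\end{thm}

\begin{proof}
Write $U=U_1\oplus U_2$ with both summands nonzero. Put $(A,\gamma)=(\Gamma(H_1),\sigma^{U_1})$. Since $U_1\oplus S\cong S$, it suffices to prove that $\gamma*\sigma^{U_2}$ is conjugate to $\gamma*\sigma^S$.

The algebra $A$ is a ${\rm II_1}$ factor and $\gamma$ is mixing. So all nonzero powers of $\gamma\ot\gamma^{\rm op}$ are outer, and $\cR=(A\ovt A^{\rm op})\rtimes\Z$ is a ${\rm II_1}$ factor. An $\cR$-module $\cH$ is an $A$-bimodule with a $\gamma$-covariant unitary $W$. By ($\Phi$1), it gives an automorphism $\gamma_\cH$ of $\Phi(A,\cH)$ whose conjugacy class depends only on $\dim_\cR\cH$. We claim that this class is the same for all dimensions in $(0,\infty]$.

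Given $0<\delta<\infty$, choose an integer $d\geq\delta$ and a projection $p\in A$ with $d\,\tau(p)^2=\delta$. For $m\in\{d,\infty\}$, let $\cH_m$ be the direct sum of $m$ copies of $\rL^2(\cR)(p\ot p^{\rm op})$. Then $\cH_d$ has dimension $\delta$ and $\cH_\infty$ has infinite dimension. As $A$-bimodules,
$$\cH_m=\bigoplus_{k\in\Z}W^k\cK_m,\qquad\text{where }\ \cK_m=\rL^2(A)p\ot\C^m\ot p\rL^2(A).$$
Put $B_m=\Phi(A,\cK_m)$. By ($\Phi$3) and the isomorphism $\rL(\F_{2d})\cong\rL(\F_\infty)$, there is a trace preserving isomorphism $pB_dp\to pB_\infty p$ that fixes $pAp$ pointwise. Since $A$ is a factor, it amplifies to a trace preserving isomorphism $\phi:B_d\to B_\infty$ that fixes $A$ pointwise. By ($\Phi$2), $\Phi(A,\cH_m)$ is the free product over $A$ of the algebras $\gamma_{\cH_m}^k(B_m)$, $k\in\Z$. The free product of the maps $\gamma_{\cH_\infty}^k\circ\phi\circ\gamma_{\cH_d}^{-k}$ conjugates $\gamma_{\cH_d}$ to $\gamma_{\cH_\infty}$. This proves the claim.

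By ($\Phi$3), $\gamma*\sigma^{U_2}=\gamma_\cH$ for $\cH=\rL^2(A)\ot(H_2)_+\ot\rL^2(A)$ and $W=\gamma\ot U_2\ot\gamma$. Since $(H_2)_+$ embeds equivariantly in a multiple of $\ell^2(\Z)$, this $\cH$ is a nonzero submodule of a multiple of $\rL^2(\cR)$. The same holds with $S$ in place of $U_2$, and the claim concludes the proof.
\end{proof}

The singular part behaves in the opposite way. The following is a free analog of the theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FS68} on Gaussian processes with Kronecker spectrum.

\begin{thm}\label{thm.chaos}
Let $U\in\cO(H)$ and $V\in\cO(K)$ be mixing. Let $\pi_0:\Gamma(K)\to\Gamma(H)$ be an isomorphism with $\pi_0\circ\sigma^V=\sigma^U\circ\pi_0$. Then $\pi_0(s(K_\rs))=s(H_\rs)$.
\end{thm}

We need a fact about translates of singular measures, of the kind studied in \cite{HMP91}.

\begin{lem}\label{lem.translate}
Let $\mu,\nu$ be probability measures on $\T$. Assume that the Fourier coefficients of $\mu$ tend to $0$ and that $\nu$ is singular. Then $\delta_z*\mu\perp\nu$ for $\mu$-almost every $z$.
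\end{lem}

\begin{proof}
Let $f_k$ and $g_k$ be the convolutions of $\mu$ and $\nu$ with the $k$-th Fej\'er kernel. The mass of $(\delta_z*\mu)\wedge\nu$ is at most $\int\min(\delta_z*f_k,g_k)\leq\langle\delta_z*\sqrt{f_k},\sqrt{g_k}\rangle$. So its $\mu$-integral is at most $\langle\mu*\sqrt{f_k},\sqrt{g_k}\rangle$. Since $\nu$ is singular, $g_k\to0$ almost everywhere. Hence the unit vectors $\sqrt{g_k}$ tend to $0$ weakly in $\rL^2(\T)$. Convolution by $\mu$ is a compact operator and $\|\sqrt{f_k}\|_2=1$, so the bound tends to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.chaos}]
Identify the two algebras with one algebra $M$, with automorphism $\sigma$. Then $\rL^2(M)$ has two Fock space structures, which we distinguish by the subscripts $H$ and $K$. Let $\mu$ be a symmetric probability measure of maximal spectral type for $\sigma$ on $\rL^2(M)\ominus\C1$. Its Fourier coefficients tend to $0$.

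Take $\xi\in H$, a unit vector $\eta\in K_\rs$ with spectral measure $\nu$, and $a\in M$ with $\tau(a)=0$. Put $x_i=s_H(U^i\xi)$, $a_j=\sigma^j(a)$ and $y_k=s_K(V^k\eta)$. We compute $\tau(x_ia_jy_k)$ both as $\langle x_ia_j,y_k\rangle$ and as $\langle a_jy_k,x_i\rangle$, and obtain
\begin{equation}\label{eq.four}
\langle\ell_H(U^i\xi)a_j,y_k\rangle+\langle a_j,\ell_H(U^i\xi)y_k\rangle=\langle r_K(V^k\eta)a_j,x_i\rangle+\langle a_j,r_K(V^k\eta)x_i\rangle .
\end{equation}
The creation operators define equivariant isometries from $H_\C\ot\rL^2(M)$ and from $\rL^2(M)\ot K_\C$ into $\rL^2(M)$. So the first term has the form $\langle U^{i-k}\xi\ot\sigma^{j-k}(a),\zeta\rangle$ for a fixed vector $\zeta$, and similarly for the others. By the spectral theorem, the four terms are the Fourier coefficients $\int z_1^iz_2^jz_3^k\,{\rm d}m$ of complex measures $m=m_1,\ldots,m_4$ on the group $\{z\in\T^3:z_1z_2z_3=1\}$, where
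\begin{itemize}
\item $m_1\ll\mu\ot\mu$ in the coordinates $(z_1,z_2)$;
\item $m_2,m_4\ll\mu\ot\nu$ in the coordinates $(z_1,z_3)$;
\item $m_3\ll\mu\ot\nu$ in the coordinates $(z_2,z_3)$.
\end{itemize}
When $(z_1,z_2)$ has law $\mu\ot\mu$, the law of $z_3$ given $z_1$ is $\delta_{\bar z_1}*\mu$. So Lemma \ref{lem.translate} shows that $m_1$ is singular to $m_2$ and $m_4$. Conditioning on $z_2$ instead, $m_1$ is singular to $m_3$. By \eqref{eq.four}, $m_1=m_3+m_4-m_2$. Hence $m_1=0$.

Thus $s_K(\eta)$ is orthogonal to $\ell_H(\xi)a$ for all $\xi$ and all centered $a$, that is, to $H_\C^{\ot k}$ for all $k\geq2$. Being centered and selfadjoint, it belongs to $s_H(H)$. Its spectral measure is singular, so it belongs to $s_H(H_\rs)$. The reverse inclusion follows by symmetry.
\end{proof}

\section{Proofs of Theorems \ref{thmA}, \ref{thmB} and Corollary \ref{corC}}\label{sec.proofs}

The following dichotomy is a noncommutative version of Rudolph's theorem \cite{Ru85} that weakly mixing isometric extensions of mixing systems are mixing.

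\begin{lem}\label{lem.dichotomy}
Let $\beta$ be a mixing automorphism of a separable ${\rm II_1}$ factor $M$. Let $\cH$ be a left $M$-module of finite dimension and $W$ a unitary on $\cH$ with $WxW^*=\beta(x)$ for all $x\in M$. Then $W$ is mixing or $W$ has an eigenvector.
\end{lem}

\begin{proof}
Embed $\cH$ in $\rL^2(M)^{\oplus k}$ with $k<\infty$, and extend each $W^t$ by zero. Since $W^t\beta^{-t}$ commutes with $M$, every matrix entry of $W^t$ has the form $a\mapsto\beta^t(a)c_t$ for a contraction $c_t\in M$. For finitely many $a_i,b_i\in M$,
$$\Bigl|\sum_i\langle\beta^t(a_i)c_t,b_i\rangle\Bigr|^2\leq\Bigl\|\sum_ib_i^*\beta^t(a_i)\Bigr\|_2^2=\sum_{i,j}\tau\bigl(b_jb_i^*\,\beta^t(a_ia_j^*)\bigr).$$
As $t\to\infty$, the right side tends to $\|\sum_ib_i^*\ot a_i\|_2^2$. So every weak limit point $Z$ of $W^t$, $t\to\infty$, is a Hilbert--Schmidt operator, and it commutes with $W$. If some $Z$ is nonzero, then $Z^*Z$ has a nonzero finite dimensional eigenspace. This space is $W$-invariant.
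\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
Let $\pi$ be a stable outer conjugacy. Then $P=\Gamma(H)$ is a ${\rm II_1}$ factor. Write $\widetilde P=\Gamma(H\oplus H)=P*P_2$, and put
$$\cM=P\ovt\rB(\ell^2),\qquad\cMt=\widetilde P\ovt\rB(\ell^2),\qquad\sigma=\sigma^{U\oplus U}\ot\id,\qquad e=1\ot e_{00}.$$
The rotations of $H\oplus H$ induce Popa's malleable deformation \cite{Po01,Po06}. This is a trace preserving flow $(\alpha_s)$ on $\cMt$ that commutes with $\sigma$ and satisfies $\alpha_{\pi/2}(P)=P_2$.

Let $w\in\cM$ be the unitary associated with $\pi$. Put $\beta=\Ad w\circ\sigma$ on $\cMt$ and $p=\pi(1\ot e_{00})$. Then $p$ is finite and $\beta(p)=p$. Put $M=p\cM p$ and $\Mt=p\cMt p$. Through $\pi$, we identify $(M,\beta)$ with $(\Gamma(K),\sigma^V)$. Consider the $M$-module $\cH=p\rL^2(\cM)e$ and the covariant unitary $W\zeta=w\sigma(\zeta)$.

\emph{We claim that $W$ has an eigenvector.} Assume that it does not. By Lemma \ref{lem.dichotomy}, $W$ is mixing. For $s\in\R$, define a unitary $W_s$ on the $\Mt$-module $\cH_s=p\rL^2(\cMt)\alpha_s(p)$ by
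$$W_s\zeta=w\,\sigma(\zeta)\,\alpha_s(w)^* .$$
Splitting off the outer letters of reduced words gives equivariant bimodule decompositions
$$\rL^2(\widetilde P)\ominus\rL^2(P)=\rL^2(P)\ot\cL\ot\rL^2(P),\qquad\rL^2(\widetilde P)=\rL^2(P)\ot\cL'\ot\rL^2(P_2).$$
It follows that $\cH_0\ominus\rL^2(M)\cong\cH\ot\cL\ot\overline\cH$ and $\cH_{\pi/2}\cong\cH\ot\cL'\ot\overline\cH$. On these spaces, $W_0$ and $W_{\pi/2}$ are tensor products of $W$ with another unitary, so they are mixing. In particular, $\beta$ is a mixing automorphism of $\Mt$.

Let $s=\pi/2k$ for an integer $k\geq1$. We show that $W_s$ is mixing. Otherwise it has an eigenvector $z$, by Lemma \ref{lem.dichotomy}. Then $zz^*\in\rL^1(\Mt)$ is $\beta$-invariant, so we may assume that $zz^*=p$. Comparing traces, $z^*z=\alpha_s(p)$. But then $z\,\alpha_s(z)\cdots\alpha_{(k-1)s}(z)$ is a nonzero eigenvector of the mixing unitary $W_{\pi/2}$, which is impossible.

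Let $C$ be the constant of Theorem \ref{thm.key} and fix $n$ with $Cn^{-1/5}<1/2$. Since $V$ is mixing and $K_\rs\neq0$, some nonzero vector in $K_+$ has a nonatomic singular spectral measure. Cutting this measure into $n$ pieces gives unit vectors $\xi_1,\ldots,\xi_n$ as in Theorem \ref{thm.key}. Put $y_b=s(\xi_b)\in M$.

As $s\to0$, we have $\|\alpha_s(p)-p\|_2\to0$. So there are partial isometries $u_s\in\cMt$ with $u_su_s^*=p$, $u_s^*u_s=\alpha_s(p)$ and $\|u_s-p\|_2\to0$. Fix $s=\pi/2k$ so small that the automorphism $\rho=\Ad u_s\circ\alpha_s$ of $\Mt$ satisfies
\begin{equation}\label{eq.close}
\Re\langle y_b,\rho(y_b)\rangle\geq1/2\qquad\text{for all }b\leq n .
\end{equation}
Each $W_s^t(u_s)$ is a partial isometry with the same supports as $u_s$. Directly from the definitions,
$$W_s^t(u_s)\;\alpha_s(\beta^t(x))\;W_s^t(u_s)^*=\beta^t(\rho(x))\qquad\text{for }x\in\Mt .$$
So the unitaries $v_t=u_s\,W_s^t(u_s)^*\in\Mt$ satisfy $\rho\circ\beta^t=\Ad v_t\circ\beta^t\circ\rho$. Hence, for all $t$ and $b$,
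$$\bigl\langle v_t\,s(V^t\xi_b)\,v_t^*,\ \rho(s(V^t\xi_b))\bigr\rangle=\langle\beta^t(y_b),\beta^t(\rho(y_b))\rangle=\langle y_b,\rho(y_b)\rangle .$$
Moreover, $\tau(v_{t'}^*v_t)=\Tr(p)^{-1}\langle W_s^{t'-t}u_s,u_s\rangle_{\Tr}$, which tends to $0$ as $|t-t'|\to\infty$. By Lemma \ref{lem.ext}, $M\subset\Mt$ has the extension property. Theorem \ref{thm.key} now contradicts \eqref{eq.close}, and the claim is proved.

Let $z\in\cH$ be an eigenvector of $W$. Since $zz^*\in\rL^1(M)$ is $\beta$-invariant, we may assume that $z$ is a partial isometry with $zz^*=p$. The projection $q=z^*z\in P$ is $\sigma^U$-invariant, and $\pi_0=\Ad z^*$ conjugates $(M,\beta)$ to $(qPq,\sigma^U)$. As $\beta$ is ergodic, $q$ is a minimal projection of the fixed point algebra of $\sigma^U$.

Suppose that $U$ has a nonzero finite dimensional invariant subspace, with orthonormal basis $(\zeta_i)$. Then $\sum_is(\zeta_i)^2$ is a fixed element with a nonatomic distribution, so the fixed point algebra has no minimal projection. This is a contradiction. So $\sigma^U$ is ergodic and $q=1$. Thus $\pi_0:\Gamma(K)\to\Gamma(H)$ is a conjugacy. The isomorphisms $\pi$ and $\pi_0\ot\id$ are intertwined by $z$ on a nonzero corner, so they differ by an inner automorphism. Finally, $U$ is mixing because $\sigma^U$ is. The last assertion of the theorem is then Theorem \ref{thm.chaos}.
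\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
The implication (ii) $\Rightarrow$ (i) is trivial. Since $\sigma^U=\sigma^{U_\rs}*\sigma^{U_\ac}$, Theorem \ref{thm.isom} gives (iii) $\Rightarrow$ (ii).

Assume (i). If $U_\rs$ and $V_\rs$ are both zero, then (iii) holds. Otherwise, by symmetry, we may apply Theorem \ref{thmB}. It gives $U_\rs\cong V_\rs$ and an isomorphism $\Gamma(K)\to\Gamma(H)$ that maps $\Gamma(K_\rs)$ onto $\Gamma(H_\rs)$. So $K_\ac=0$ if and only if $H_\ac=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
We only assume that a single isomorphism $\pi$ is a stable outer conjugacy from $\sigma^{V_t}$ to $\sigma^{U_t}$ for every $t\in\R$. A representation of $\R$ has the same singular subspace as its time one transformation. So Theorem \ref{thmB} applies to $V_1$ and $U_1$. After an inner perturbation, $\pi=\pi_0\ot\id$, where $\pi_0$ conjugates $\sigma^{V_1}$ to $\sigma^{U_1}$ and maps $s(K_\rs)$ onto $s(H_\rs)$.

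For each $t$, the automorphism $\pi_0\circ\sigma^{V_t}\circ\pi_0^{-1}\circ\sigma^{U_{-t}}$ is inner and commutes with $\sigma^{U_1}$. A unitary that implements it is an eigenvector of the mixing automorphism $\sigma^{U_1}$, hence a scalar. So $\pi_0$ conjugates the two flows, and $U_\rs\cong V_\rs$. If $K=K_\rs$, then $\Gamma(H_\rs)=\Gamma(H)$, and so $H=H_\rs$.
\end{proof}

\section{Further remarks and proof of Corollary \ref{corD}}\label{sec.further}

\begin{remark}\label{rem.sharp}
Theorem \ref{thmB} fails for the bilateral shift of multiplicity one. Write $\F_2=\langle a,g\rangle$ and let $G$ be the normal subgroup generated by $a$. It is free on the elements $g^kag^{-k}$, $k\in\Z$. So the free Bogoljubov automorphism of the shift is $\sigma=\Ad g$ on $\rL(G)$. The automorphism $a\mapsto a$, $g\mapsto ag$ of $\F_2$ induces an automorphism $\pi$ of $\rL(G)$ with $\pi\circ\sigma\circ\pi^{-1}=\Ad a\circ\sigma$. If an inner perturbation of $\pi$ commuted with $\sigma$, the permutation $h\mapsto aghg^{-1}$ of $G$ would have an eigenvector in $\ell^2(G)$. But all its orbits are infinite, because $(ag)^k$ is not conjugate to $g^k$ for $k\neq0$.
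\end{remark}

\begin{remark}\label{rem.typeIII}
Theorem \ref{thmA} suggests that a mixing free Araki--Woods factor should also remember the singular part of its representation. We have not proved this. The missing ingredient is a nontracial version of Proposition \ref{prop.matrix}. There, a process with $d$ frequencies has about $dN^2$ degrees of freedom, against about $N^2$ for each sampled unitary. In a matrix model of a free Araki--Woods factor, the modular flow is implemented by the density matrix. All values of the process are then unitarily conjugate, and this count is lost.
\end{remark}

\begin{proof}[Proof of Corollary \ref{corD}]
The ``if'' parts follow from Theorem \ref{thmA} and from functoriality. Assume that $M_\lambda(V)\cong M_\lambda(U)$, where $0<\lambda\leq1$. The discrete and the continuous decomposition are unique \cite[Theorems XII.1.1 and XII.2.1]{Ta03}. So there is an isomorphism
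$$\Theta:\Gamma(K)\ovt R_{0,1}\to\Gamma(H)\ovt R_{0,1}$$
that intertwines the defining actions of $\Z$ or $\R$ modulo inner automorphisms. In particular, $\Gamma(H)$ is a factor. We also have $H\neq0$, since $\Gamma(K)$ is nonamenable. So $\Gamma(K)$ and $\Gamma(H)$ are ${\rm II_1}$ factors without property Gamma.

We use Popa's uniqueness of the McDuff decomposition \cite[Theorem 5.1]{Po06}. It says that if $N_1\ovt R_1=N_2\ovt R_2$, where the $N_i$ are ${\rm II_1}$ factors without property Gamma and the $R_i$ are hyperfinite ${\rm II_1}$ factors, then $N_1=N_2^r$ and $R_1=R_2^{1/r}$ for some $r>0$, after a unitary conjugacy. Apply this to finite corners and amplify. We find that $\Theta\ot\id_{\rB(\ell^2)}$ is an inner perturbation of $\pi\ot\pi'$, where
$$\pi:\Gamma(K)\ovt\rB(\ell^2)\to\Gamma(H)\ovt\rB(\ell^2)$$
is an isomorphism and $\pi'$ is an automorphism of $R_{0,1}$.

A tensor product of automorphisms of factors is inner only if both are inner. So for $\lambda<1$, $\pi$ is a stable outer conjugacy from $\sigma^V$ to $\sigma^U$, and Theorem \ref{thmA} gives (i). For $\lambda=1$, $\pi$ is a stable outer conjugacy from $\sigma^{V_t}$ to $\sigma^{U_t}$ for every $t$, and the proof of Corollary \ref{corC} gives (ii).
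\end{proof}

\end{document}
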